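\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Hard Hexagons at the Yang--Lee Edge]{Rogers--Ramanujan Functions and
Hard Hexagons at the Yang--Lee Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the independence polynomial of a triangular lattice torus at the
activity $(11-5\sqrt5)/2$. After division by a bulk factor, it converges to
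the modular invariant formed from the two Rogers--Ramanujan functions. The
low-lying spectrum of the transfer matrix converges, with multiplicities, to
that of the non-unitary minimal model with central charge $-22/5$. This proves
the conformal spectrum predicted for the Yang--Lee edge, in the case of hard
hexagons.
\end{abstract}

\maketitle

\section{Introduction}

In Ref.~\cite{Hikami}, Hikami related the half-derivatives of the
Andrews--Gordon series to finite sums at roots of unity, among them Kashaev's
invariant of the $(2,2m+1)$-torus knot. These sums inherit the modular
transformation law up to an asymptotic series. For $m=2$ the underlying theta
series, divided by the Dedekind $\eta$-function, are
\begin{align*}
 \cG(\tau)&=q^{-1/60}\sum_{n\ge0}\frac{q^{n^2}}{(q)_n}
   =\frac{q^{-1/60}}{(q,q^4;q^5)_\infty},&
 \cH(\tau)&=q^{11/60}\sum_{n\ge0}\frac{q^{n^2+n}}{(q)_n}
   =\frac{q^{11/60}}{(q^2,q^3;q^5)_\infty},
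\end{align*}
where $q=\e^{2\pi\I\tau}$. The law is given by the matrix $\mathbf M^{(5)}$ of
that paper:
\begin{equation}\label{modular}
 \begin{pmatrix}\cG\\ \cH\end{pmatrix}(-1/\tau)
 =\begin{pmatrix}a_0&b_0\\ b_0&-a_0\end{pmatrix}
  \begin{pmatrix}\cG\\ \cH\end{pmatrix}(\tau),\qquad
 a_0=\frac2{\sqrt5}\cos\frac\pi{10},\quad b_0=\frac2{\sqrt5}\cos\frac{3\pi}{10}.
\end{equation}

The functions $\cG,\cH$ are also the characters of the minimal model with
central charge $-22/5$. Cardy~\cite{Cardy} identified this theory with the
Yang--Lee edge singularity~\cite{Fisher} in two dimensions, and its torus
partition function is $|\cG|^2+|\cH|^2$~\cite{ISZ}. The singularity of a
hard-core gas at negative activity is expected to be of the same
type~\cite{BL,LF}. So the Rogers--Ramanujan functions themselves should be
limits of finite sums over independent sets. Our aim is to prove this for the
triangular lattice.

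Put $\omega=\e^{2\pi\I/3}$ and $\varphi=(1+\sqrt5)/2$. For a sublattice $L$ of
the triangular lattice $\Z[\omega]$ let
\[
 Z_L(z)=\sum_{I}z^{|I|},
\]
where $I$ runs over the subsets of $\Z[\omega]/L$ with no two adjacent points.
This is the partition function of the hard hexagon model. We set
\[
 z_*=-\varphi^{-5}=\frac{11-5\sqrt5}{2},\qquad
 \kappa=\frac{6\sqrt3}{5}\,\frac{\sin^2(\pi/5)}{\sin^3(2\pi/5)}=0.83475\dots
\]
Our main result is the following.

\begin{theorem}\label{thm:torus}
Let $L=\Z N+\Z(K+M\omega)$ with $K,M,N\in\Z$. If $N\to\infty$ and
$(K+M\omega)/N\to\tau$ with $\Im\tau>0$, then
\[
 \frac{Z_L(z_*)}{\kappa^{MN}}\longrightarrow|\cG(\tau)|^2+|\cH(\tau)|^2 .
\]
\end{theorem}

This covers the dilations $nL_0$ of every fixed sublattice $L_0$ of finite
index. The limit depends only on the conformal class of the torus. As an
illustration, $L=3\Z[\omega]$ has $Z_L=3(1+z)^3-2$, and the ratio is $1.318$
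against the limit $1.325$ at $\tau=\omega$.

Let $V_N(z)$ be the row-to-row transfer matrix of the model on a cylinder of
circumference $N$, and write
$|\cG|^2+|\cH|^2=\sum n(h,h')\,q^h\bar q^{\,h'}$.

\begin{theorem}\label{thm:spec}
Fix a real number $R\notin\frac1{30}\Z$. For large $N$, the eigenvalues of
$V_N(z_*)$ of modulus at least $\kappa^N\e^{-\sqrt3\pi R/N}$, counted with
algebraic multiplicity, correspond bijectively to the pairs $(h,h')$ with
$h+h'<R$, counted $n(h,h')$ times. The eigenvalue attached to $(h,h')$ is
\[
 \kappa^N\exp\Bigl(\frac{2\pi\I}{N}(\omega h-\bar\omega h')+o(N^{-1})\Bigr).
\]
\end{theorem}

In particular the effective central charge is $2/5$, and so is the first
scaled gap. The proof also confirms that $z_*$ is the edge. Let $\log\kappa(z)$
be the Mayer series of the model, that is, the formal limit of
$|\Z[\omega]/L|^{-1}\log Z_L(z)$ as the torus grows.

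\begin{theorem}\label{thm:edge}
The Mayer series has radius of convergence $\varphi^{-5}$. As $z\searrow z_*$,
\[
 \log\kappa(z)=\log\kappa+6\cdot5^{-5/4}\,(1-z/z_*)^{5/6}+O(1-z/z_*).
\]
\end{theorem}

The location and exponent in Theorem~\ref{thm:edge} have long been read off
from Baxter's solution~\cite{Baxter80,BaxterBook}, whose derivation makes
analyticity assumptions; see Refs.~\cite{Dhar,BL,AJJMM}. The work closest to
Theorems~\ref{thm:torus} and~\ref{thm:spec} is that of Bajnok, El Deeb and
Pearce~\cite{BDP}. They obtain the Lee--Yang spectrum from the Forrester--Baxter
model~\cite{FB} used below, starting from patterns of zeros of the eigenvalues
that are found numerically. On the rigorous side, the height function of the
six-vertex model is now known to have a conformally invariant limit in a range
of parameters~\cite{DKLM,ADHLM}. We know of no earlier proof that the spectrum
of a lattice model converges to that of a non-unitary minimal model.

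We assume nothing about the zeros, and we never classify them. We show that one
eigenvalue dominates all others, that a dilogarithm identity fixes the
low-lying energies modulo integers, and that the symmetry of the torus then
forces the multiplicities. Several tools come from earlier work. The functional
equation is due to Baxter and Pearce~\cite{BP}, and the passage to the
six-vertex model follows Refs.~\cite{Pasquier,DSZ}. The integral equation for
the ground state is a lattice form of Zamolodchikov's~\cite{Zam}; for the
contraction argument compare Ref.~\cite{HR}. Computing conformal weights by
continuing the dilogarithm is an idea of Kl\"umper and Pearce~\cite{KP}. We do
not treat correlation functions, or the Andrews--Gordon series with $m>2$.

We write $x=\Re\theta$, $f^\pm(\theta)=f(\theta\pm\I\pi/3)$,
$S_y=\{|\Im\theta|\le y\}$ and $S=S_{\pi/3}$. The following standard facts will
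be needed.
\begin{itemize}
\item If $g$ is bounded and holomorphic on $S$, then Cauchy's theorem gives, on
$\R$,
\begin{equation}\label{cauchy}
 g=k*(g^++g^-),\qquad k(x)=\frac{3}{4\pi\cosh(3x/2)},\qquad\int k=\frac12 .
\end{equation}
This is also Poisson's formula for $S$ at real points.
\item The dilogarithm satisfies~\cite{Zagier}, for $y>0$,
\begin{equation}\label{dilog}
\begin{gathered}
 \Li_2(-y)+\Li_2(-1/y)=-\frac{\pi^2}6-\frac12\log^2y,\\
 \Li_2(1/\varphi)=\frac{\pi^2}{10}-\log^2\varphi,\qquad
 \Li_2(-\varphi)=-\frac{\pi^2}{10}-\log^2\varphi .
\end{gathered}
\end{equation}
\end{itemize}

Section~\ref{sec:transfer} constructs the ground state, and
Section~\ref{sec:low} treats the states close to it.
Theorems~\ref{thm:torus} and~\ref{thm:spec} are proved in
Section~\ref{sec:main}, and Theorem~\ref{thm:edge} in Section~\ref{sec:edge}.

\section{Transfer Matrix and Ground State}\label{sec:transfer}

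Fix $\lambda=3\pi/5$. For $0<t\le\infty$ put $p=\e^{-\pi t}$ and
\[
 s(u)=\sin u\prod_{n\ge1}(1-2p^{2n}\cos2u+p^{4n}).
\]
Up to a constant this is $\vartheta_1(u)$, and $s=\sin$ at $t=\infty$. We place
particles on the square lattice with no two adjacent. Label the corners of a
face $a,b,c,d$ counterclockwise from the lower left. The weight of a face is
\begin{gather*}
 W_0=\frac{s(2\lambda+u)}{s(2\lambda)},\qquad
 W_a=\frac{s(u)}{\sqrt{s(\lambda)s(2\lambda)}},\qquad
 W_b=\frac{s(\lambda-u)}{s(\lambda)},\\
 W_{ac}=\frac{s(2\lambda-u)}{s(2\lambda)},\qquad
 W_{bd}=\frac{s(\lambda+u)}{s(\lambda)},
\end{gather*}
according as it is empty, has one particle at $a$ or $c$, has one at $b$ or
$d$, has particles at $a$ and $c$, or has particles at $b$ and $d$. The square
root is taken positive imaginary.

For periodic rows $\sigma,\sigma'$ of length $N\ge3$, let
$T(u)_{\sigma\sigma'}$ be the product of the $N$ faces between them. Note that
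\begin{equation}\label{once}
 \text{each particle of $\sigma$ or $\sigma'$ lies on one diagonal $ac$ and on one
 diagonal $bd$.}
\end{equation}
The matrices $T(u)$ commute, and
\begin{equation}\label{BP}
 T(u)T(u+\lambda)=\Bigl(\frac{s(\lambda+u)s(\lambda-u)}{s(\lambda)^2}\Bigr)^N
 +\Bigl(\frac{s(u)}{s(\lambda)}\Bigr)^NT(u-2\lambda).
\end{equation}
For $\lambda=\pi/5$ these are results of Refs.~\cite{Baxter80,BP}. They are
identities between power series in $p$, so the Galois conjugation
$\e^{\pi\I/5}\mapsto\e^{3\pi\I/5}$ gives them for our $\lambda$; see also
Ref.~\cite{BDP}.

Here is a check of eq.~\eqref{BP} that is valid for both parities of $N$. An
entry of the left side is the trace of a product of steps from column to
column. A column with both outer sites empty carries the space $\mathbb C^2$ of
values of the middle site, and the other columns carry $\mathbb C$. Put
$r=s(\lambda)/\sqrt{s(\lambda)s(2\lambda)}$. The vector $(1,r)$ in the first
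space, together with the line of a column with both outer sites occupied, is
invariant under all steps. There each step has weight
$s(\lambda+u)s(\lambda-u)/s(\lambda)^2$, up to factors $r^{\pm1}$ that cancel
around the row. On the quotient, with coordinate $v_1-v_2/r$, the steps have
weights $s(u)W(u-2\lambda)/s(\lambda)$, up to factors $(-r^2)^{\pm1}$ that also
cancel. The only identity used is the case $N=1$ of eq.~\eqref{BP}, which is an
instance of the addition formula for $\vartheta_1$.

The matrix $T(0)$ is the cyclic shift. At $u=\pi/5$ we have $W_{ac}=0$ and
$W_0W_{bd}=W_b^2$. Hence $T(\pi/5)/W_0^N$ is conjugate to $V_N(z)$ with
\begin{equation}\label{zt}
 z=(W_aW_b/W_0^2)^2=-\bigl(s(\pi/5)/s(2\pi/5)\bigr)^5 .
\end{equation}
This equals $z_*$ at $t=\infty$.

We now normalize. Put $u=\lambda/2+3\I\theta/5$ and $\ell=5\pi t/3$, so that
$u=\pi/5$ and $u=0$ correspond to $\theta=\I\pi/6$ and $\theta=\I\pi/2$. Define
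\[
 \rho=-\frac{s(\lambda)s(u+2\lambda)}{s(u+\lambda)s(u+3\lambda)},\qquad
 B(\theta)=\frac{\cosh\theta+\sqrt3/2}{\cosh\theta-\sqrt3/2},\qquad
 B_t(\theta)=\prod_{n\in\Z}B(\theta+n\ell),
\]
with $B_\infty=B$. Then $B_t^+B_t^-=B_t$, and $|B_t|\ge1$ on $S_{\pi/2}$. The
function $\nu=\rho/B_t$ is even, positive on $\R$, and holomorphic without
zeros for $|\Im\theta|<5\pi/6$.

Triangularize the matrices $T(u)$ simultaneously. For each diagonal entry
$\Lambda(u)$ put
\[
 Y(\theta)=\rho^N\Lambda(u),\qquad f(\theta)=\nu^N\Lambda(u)=Y/B_t^N,\qquad
 \varepsilon=B_t^{-N}.
\]
We call the functions $f$ \emph{states}, and write $\cF_N$ for their list, with
repetitions. The function $Y$ has period $5\pi\I/3$. For finite $t$ it also has
period $\ell$. Indeed $\rho W_0$ has this period, while the ratios of
$W_a,W_b,W_{ac},W_{bd}$ to $W_0$ are multiplied by
$\zeta^2,\zeta^3,\zeta^4,\zeta^6$, where $\zeta=\e^{2\I\lambda}$, and these
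factors cancel by~\eqref{once}. Eq.~\eqref{BP} becomes
\begin{equation}\label{Y}
 Y^+Y^-=1+Y,\qquad f^+f^-=f+\varepsilon .
\end{equation}
At $t=\infty$, $Y$ is a rational function of $\e^{6\theta/5}$, finite as
$x\to\pm\infty$, with poles only at $\pm\I\pi/6$ modulo its period. By
eq.~\eqref{Y} its limits lie in $\{\varphi,-1/\varphi\}$. In all cases the
states are bounded on $S_{\pi/2}$.

Two symmetries will be used. Replacing $u$ by $\lambda-u$ exchanges the two
diagonals, up to factors that cancel by~\eqref{once}. So $T(\lambda-u)$ is the
transpose of $T(u)$, and $f(\theta)\mapsto f(-\theta)$ permutes $\cF_N$. Also,
reflecting an $M\times N$ torus in the diagonal $ac$ preserves all weights.
Therefore
\begin{equation}\label{cross}
 \sum_{f\in\cF_N}f(\theta)^M=\sum_{f\in\cF_M}f(\theta)^N
 =\sum_{f\in\cF_M}f(-\theta)^N .
\end{equation}

Call a state \emph{positive} if it is positive on $\R$ and bounded away from
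zero on $S$.

\begin{prop}\label{prop:ground}
For every $t$ and $N$, exactly one member $f_0$ of $\cF_N$ is positive. It is
even, depends continuously on $t$, and satisfies $1\le|f_0|\le\varphi$ on $S$.
On $\R$,
\begin{equation}\label{TBA}
 \log f_0=k*\log(f_0+\varepsilon).
\end{equation}
\end{prop}

\begin{proof}
A positive state satisfies eq.~\eqref{TBA}, by eqs.~\eqref{cauchy}
and~\eqref{Y}. The map $y\mapsto k*\log(\e^y+\varepsilon)$ contracts the
supremum norm by the factor $1/2$. It preserves evenness and the condition
$0\le y\le\log\varphi$. So all positive states are the same even function, with
values in $[1,\varphi]$ on $\R$. On $\partial S$ we have
$|f_0|^2=f_0(x)+\varepsilon(x)\in[1,\varphi^2]$, which gives the bounds on $S$.
It remains to show that the number of positive states is one.

We use the following criterion. Suppose that $|f/f_1-1|\le1/10$ on
$S\cap\{|x|\le\ell/2\}$, where $f_1$ is holomorphic, bounded away from zero,
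and positive at real points. Then the state $f$ is positive. Indeed,
$f^*(\theta)=\overline{f(\bar\theta)}$ also satisfies eq.~\eqref{Y}, and by
periodicity $|f/f^*-1|<1/4$ on all of $S$. Eq.~\eqref{cauchy} for $\Log(f/f^*)$
gives $\Arg f=k*\Arg(f+\varepsilon)$ on $\R$. Since
$|\Arg(f+\varepsilon)|\le|\Arg f|$, we get $\Arg f=0$.

Let $t_n\to t\in(0,\infty]$. The matrices $\nu^NT$ at $t_n$ and at $t$ differ by
$o(1)$, uniformly on $S\cap\{|x|\le\ell_n/2\}$. For $t=\infty$ this holds
because $s(u)/\sin u\to1$ uniformly for $|\Im u|\le\pi t_n/2$, and
$B_{t_n}/B\to1$ uniformly for $|x|\le\ell_n/2$. Triangularize by unitary
matrices and pass to a subsequence along which these converge. The lists of
states then converge term by term, uniformly on the same sets. A limit of
positive states is positive, by the bound $|f_0|\ge1$. States converging to a
positive state are eventually positive, by the criterion. So the number of
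positive states is independent of $t$, and $f_0$ is continuous in $t$.

Finally let $t\to0$. Put $d(y)=\operatorname{dist}(y,\pi/2+\pi\Z)$. By Jacobi's
imaginary transformation,
\[
 |s(y+\I y')|\le2C_t\exp\bigl((y'^2-d(y)^2)/\pi t\bigr)\cdot O(1)
\]
for a constant $C_t$, and the reverse inequality holds, up to a bounded factor,
if $y$ stays away from $\pi\Z$. On $S$ we have $\Re u=v\pi/10$ with
$1\le v\le5$. In units of $\pi/(100t)$, the logarithms of the moduli of
$W_a/W_0$, $W_{ac}/W_0$, $W_b/W_0$, $W_{bd}/W_0$ are therefore at most
\[
 4v-20,\qquad\max(8v-40,-12v),\qquad-4v,\qquad\max(-8v,12v-80),
\]
up to $o(1)$. By~\eqref{once}, each particle contributes at most
\[
 \max(4v-20,-6v)+\max(-4v,6v-40)\le-10 .
\]
So $T(u)/W_0^N$ tends, uniformly on $S$, to the projection on the empty row.
One diagonal entry of its triangular form tends to $1$, and the others tend to
$0$. The first gives a positive state, by the criterion with
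$f_1=(\nu W_0)^N$, and it occurs only once in $\cF_N$.
\end{proof}

From now until Section~\ref{sec:edge} we take $t=\infty$. The matrices $T(u)$
have non-real entries, but their eigenvalues have a reality property.

\begin{prop}\label{prop:real}
Every state is real on $\R$.
\end{prop}

\begin{proof}
Let $\beta=2\cos\lambda=-1/\varphi$. The matrix
$\mathbf A=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ records the allowed
pairs of neighbouring occupation numbers. It has eigenvalues $\varphi,\beta$,
and $\psi=(\psi_0,\psi_1)=(\beta,1)$ is an eigenvector for $\beta$. The weight
of a face with occupation numbers $a,b,c,d$, multiplied by $\sin\lambda$, is
\[
 \sin(\lambda-u)\,\delta_{ac}
 +\sin u\;\delta_{bd}\,\psi_a^{1/2}\psi_c^{1/2}/\psi_b .
\]
Expand $\Tr T(u_1)\cdots T(u_M)$ accordingly. Each term selects a diagonal in
every face, and the resulting clusters are separated by loops on the torus. A
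cluster with occupation number $a$ and Euler characteristic $\chi$ receives the
factor $\psi_a^\chi$, and each loop receives an entry of $\mathbf A$. Summing
over the innermost clusters first, we obtain a factor $\beta$ for each
contractible loop. What remains is $\Tr\mathbf A^n=\varphi^n+\beta^n$, where
$n\ge0$ is the number of non-contractible loops.

Orient the loops in all ways, with a factor $\e^{\pm\I\lambda/4}$ for each
quarter turn. This reproduces $\beta$ for a contractible loop, and gives $1$
for each orientation of a non-contractible one. The non-contractible loops are
parallel. So if $(m,m')$ is the total homology class and $g=\gcd(m,m')$, the
factor $\varphi^n+\beta^n$ is reproduced by the weight
$\cos(\pi g/5)+\cos(3\pi g/5)$. This weight depends only on $(m,m')$ modulo
$10$.

Summing over the ways of joining the arrows in each face gives the six-vertex
model with weights $\sin(\lambda-u)$, $\sin u$ and
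$\e^{\pm\I(\lambda/2-u)}\sin\lambda$. The two phases occur equally often in a
row and cancel. Expanding the weight of $(m,m')$ as a Fourier series in $m'$,
we obtain
\begin{equation}\label{sixv}
 \Tr T(u_1)\cdots T(u_M)
 =\sum_m\sum_{\xi^{10}=1}c_{m,\xi}\Tr T_{m,\xi}(u_1)\cdots T_{m,\xi}(u_M),
\end{equation}
with constants $c_{m,\xi}$ independent of $M$ and the $u_i$. Here $T_{m,\xi}$ is
the six-vertex transfer matrix with weights
$(\sin(\lambda-u),\sin u,\sin\lambda)/\sin\lambda$, vertical flux $m$, and a
factor $\xi^{\pm1}$ for the horizontal arrow on a seam.

For fixed $m,\xi$ these matrices commute~\cite{BaxterBook}. Transposing, and
reversing the horizontal arrows, exchanges the first two weights and inverts
$\xi$. Hence $T_{m,\xi}(u)^\dagger=T_{m,\xi}(\lambda-\bar u)$, and their
eigenvalues are real for $\Re u=\lambda/2$. Each $\Lambda$ is non-zero, since
$\Lambda(0)^N=1$, and it defines a character of the free commutative semigroup
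on the values of $u$. Distinct non-zero characters are linearly independent. So
eq.~\eqref{sixv} shows that each $\Lambda$ is an eigenvalue function of some
$T_{m,\xi}$.
\end{proof}

\begin{coro}\label{coro:dom}
Every state satisfies $f+\varepsilon\ge0$ on $\R$, $|f|\le\varphi$ on
$S_{\pi/2}$, and $|f|\le|f_0|$ on $S$.
\end{coro}

\begin{proof}
The first claim follows from $f+\varepsilon=|f^+|^2$ on $\R$.

The function $Y$ is bounded and holomorphic for $\pi/2\le\Im\theta\le7\pi/6$.
By periodicity, its values at $x+\I\pi/2$ and $x+7\pi\I/6$ are conjugate, with
product $1+Y(x+5\pi\I/6)$. So the supremum $y$ of $|Y|$ on this strip satisfies
$y^2\le1+y$, that is, $y\le\varphi$. As $|B|=1$ on $\partial S_{\pi/2}$, the
second claim follows.

Subharmonicity gives $\log|f|\le k*\log(f+\varepsilon)$ on $\R$. Let
$\delta=\sup_\R\log^+|f/f_0|$, which is finite. Then
$\log(f+\varepsilon)\le\log(f_0+\varepsilon)+\delta$, and eq.~\eqref{TBA} yields
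$\delta\le\delta/2$. Thus $|f|\le f_0$ on $\R$. Eq.~\eqref{Y} gives
$|f|\le|f_0|$ on $\partial S$, and hence on $S$.
\end{proof}

\section{Low-Lying States and the Dilogarithm}\label{sec:low}

Below, $C$ and $c$ are positive constants independent of $N$ and of the state.
We define the \emph{energy} of a state by
\[
 E=E(f)=-\int_0^1\log|f(x)/f_0(x)|\,dx\ge0 .
\]
It vanishes only for $f=f_0$, because $f=-f_0$ would violate
$f+\varepsilon\ge0$. The function $-\log|f/f_0|$ is a sum of Green functions of
$S$ and a non-negative harmonic function. For each summand, Harnack's inequality
bounds the mean over $[0,1]$ by a constant times the value at any point of a
given compact subset of the open strip. On such a subset we therefore have
\begin{equation}\label{harnack}
 |f(\theta)|\le|f_0(\theta)|\,\e^{-cE(f)} .
\end{equation}
A state is called \emph{low} if $E\le N^{-1/3}$.

\begin{lemma}\label{lem:near}
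On $S_{\pi/2}$ we have $|f_0-1|\le CN^{-1}\e^{3|x|/2}$. For large $N$, every
low state satisfies $|f-f_0|\le CE\,\e^{3|x|/2}$ there.
\end{lemma}

\begin{proof}
We first work on $S_{\pi/4}$. Iterating eq.~\eqref{TBA} gives
\begin{equation}\label{Kf}
 \log f_0=\mathcal K*\log(1+\varepsilon/f_0),\qquad
 \mathcal K(x)=\sum_{n\ge1}k^{*n}(x)=\frac{2\sqrt3}{\pi}\frac{\cosh x}{2\cosh2x+1}.
\end{equation}
The sum is evaluated from the Fourier transform
$\hat k(\xi)=1/(2\cosh(\pi\xi/3))$. Eq.~\eqref{Kf} continues analytically to
$S_{\pi/4}$. There $|\mathcal K|\le C\e^{-|x|}$ and
$|\varepsilon|\le\exp(-cN\e^{-|x|})$. So both $|f_0-1|$ and $|\varepsilon|$ are
at most $C\e^{|x|}/N$ on $S_{\pi/4}$.

Let $f\ne f_0$ be low, and put $F=f/f_0$. There is $x_1\in[0,1]$ with
$|F(x_1)|\ge\e^{-E}$. Since $f+\varepsilon\ge0$ and $\varepsilon(x_1)$ is small,
$F(x_1)$ is positive, so $1-F(x_1)\le E$. The Schwarz--Pick lemma gives
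\[
 |F(\theta)-F(x_1)|\le(1-F(x_1)^2)\,\frac{d}{1-d},
\]
where $d$ is the pseudo-hyperbolic distance from $x_1$ to $\theta$ in $S$. On
$S_{\pi/4}$ we have $(1-d)^{-1}\le C\e^{3|x|/2}$. This proves the second
estimate on $S_{\pi/4}$.

To extend both estimates, let $(f_1,f_2)$ be $(f_0,1)$ or $(f,f_0)$, and let
$\delta$ be $N^{-1}$ or $E$ respectively. The constant $1$ solves eq.~\eqref{Y}
with $\varepsilon=0$. Since $|f_1-f_2|\le2\varphi$, the estimate is trivial
where $\delta\e^{3|x|/2}\ge c$. Elsewhere, if $c$ is small, $|f_1|\ge1/2$ and
$|f_2|\ge1$ on $S_{\pi/4}$. Solving eq.~\eqref{Y} for $f_i^+$, with
$\pi/12\le\Im\theta\le\pi/6$, then gives the estimate on the strip
$5\pi/12\le\Im\theta\le\pi/2$. On the remaining strip
$\pi/4\le\Im\theta\le5\pi/12$, apply the Phragm\'en--Lindel\"of principle to
$(f_1-f_2)/\cosh\bigl(\tfrac32(\theta-\I\pi/3)\bigr)$. The lower half follows by
conjugation.
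\end{proof}

The next identity holds exactly for finite $N$. For $w$ holomorphic near the
segment $J=[1-\I\pi/3,\,1+\I\pi/3]$, define the quadratic form
\[
 Q(w)=w(1)\,w^+(1)-\frac12w(1)^2-\int_{1-\I\pi/3}^{1}w\,dw^+ .
\]

\begin{prop}\label{prop:quant}
Let $f$ be a state with no zero on $J$ and with $f(1)>0$. Let $w$ be the branch
of $\log Y$ near $J$ that is real at $1$. Then
\[
 h(f):=\frac{\Li_2(-1/Y(1))-Q(w)}{4\pi^2}\ \in\
 \Bigl\{-\frac1{60},\ \frac{11}{60}\Bigr\}+\Z .
\]
\end{prop}

\begin{proof}
Put $X=-Y$, so that $X^+X^-=1-X$. For $\Re\theta>0$ the function $X$ has no
poles. It follows that each of $X$ and $X^+$ equals $1$ where the other
vanishes.

Let $\Gamma$ be the half-line from $1$ to $+\infty$, with small detours around
the zeros of $XX^+X^-$. Take $l=w+\I\pi$ as the logarithm of $X$ on $J$.
Continue it along $\Gamma$ and $\Gamma\pm\I\pi/3$ to obtain logarithms
$l_0,l_\pm$ of $X,X^\pm$ on $\Gamma$. Then $m=l_++l_-$ is a logarithm of $1-X$,
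and $m(1)=\log(1+Y(1))+2\pi\I$.

Integrate $\log X\,d\log X^+$ counterclockwise around the region between
$\Gamma$ and $\Gamma-\I\pi/3$, starting at the infinite end of $\Gamma$. The
side at infinity contributes nothing. Shrink the contour to loops from the base
point around the zeros. Modulo $4\pi^2\Z$, a zero of $X^+$ contributes $0$, and
a zero of $X$ of order $j$ contributes $2\pi\I j\,l_+(\infty)$. The orders of
the zeros of $X$ add up to $(l_-(\infty)-l_0(\infty))/2\pi\I$. Hence
\[
 -\int_\Gamma l_0\,dl_+-\int_{1-\I\pi/3}^1l\,dl^++\int_\Gamma l_-\,dl_0
 \equiv l_+(\infty)\bigl(l_-(\infty)-l_0(\infty)\bigr)\pmod{4\pi^2}.
\]
After an integration by parts this reads
\begin{equation}\label{hol}
 \int_\Gamma m\,dl_0-l_+(\infty)l_-(\infty)+l_0(1)l_+(1)
 -\int_{1-\I\pi/3}^1l\,dl^+\equiv0 .
\end{equation}

The function $\Phi=-\Li_2(X)+(m-\Log(1-X))\Log X$ is continuous modulo $4\pi^2$
across both cuts, and $d\Phi=m\,dl_0$. At infinity, $l_\pm-\Log X\in2\pi\I\Z$,
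so that $l_+l_-\equiv m\Log X-\Log^2X$. Therefore, at infinity,
\[
 \Phi-l_+l_-\equiv C_X:=-\Li_2(X)-\Log(1-X)\Log X+\Log^2X .
\]
The limit of $X$ is $-\varphi$ or $1/\varphi$, and eq.~\eqref{dilog} gives
$C_X=-9\pi^2/10$ or $-\pi^2/10$ respectively. At $\theta=1$ the inversion
formula gives
\[
 \Phi=\frac{\pi^2}6+\frac12w(1)^2+\Li_2(-1/Y(1))+2\pi\I w(1)-2\pi^2 .
\]
The last two terms of eq.~\eqref{hol} add up to
$Q(w)+\frac12w(1)^2+2\pi\I w(1)-\pi^2$. Altogether
$4\pi^2h(f)\equiv C_X+5\pi^2/6$, which is $-\pi^2/15$ or $11\pi^2/15$.
\end{proof}

Write $\langle w,g\rangle=Q(w+g)-Q(w)-Q(g)$. For $j,j'\equiv\pm1\pmod6$, direct
integration gives $\langle\e^{j\theta},\e^{j'\theta}\rangle=0$ unless $j+j'=0$,
and $\langle\e^{-\theta},\e^\theta\rangle=\pi/\sqrt3$. For $x>0$,
\[
 \log B=\sum_{j\ge1,\ j\text{ odd}}\frac4j\cos\frac{j\pi}6\;\e^{-j\theta}
 =2\sqrt3\,\e^{-\theta}+\cdots,
\]
and the terms with $3\mid j$ vanish. Therefore
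\begin{equation}\label{pair}
 Q(\log B)=0,\qquad\langle\log B,\e^{-\theta}\rangle=0,\qquad
 \langle\log B,\e^\theta\rangle=2\pi .
\end{equation}

By Lemma~\ref{lem:near}, low states are close to $1$ on $J$ and on $-J$ when $N$
is large. So we may give each of them the \emph{label} $(h,h')$, where $h=h(f)$
and $h'$ is the value of $h$ for the state $f(-\theta)$. Put $\Delta=h+1/60$ and
$\Delta'=h'+1/60$. These numbers lie in $\{0,1/5\}+\Z$.

\begin{prop}\label{prop:asym}
As $N\to\infty$, the following hold locally uniformly for $|\Im\theta|<\pi/2$.
\begin{enumerate}
\item $N\log f_0\to\frac\pi{15}\cosh\theta$, and $f_0$ has
$\Delta=\Delta'=0$ for large $N$.
\item Uniformly over the low states $f\ne f_0$,
\[
 \log(f/f_0)=-\frac{2\pi}N\bigl(\Delta\e^\theta+\Delta'\e^{-\theta}\bigr)+o(E).
\]
Moreover $cNE\le\Delta+\Delta'\le CNE$ and $\Delta,\Delta'\ge-o(NE)$.
\end{enumerate}
\end{prop}

\begin{proof}
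It suffices to prove the claims along a subsequence of any given sequence. By
Lemma~\ref{lem:near} we may assume that $N(f_0-1)$, or $(f-f_0)/E$, converges to
a function $\gamma$ with $|\gamma|\le C\e^{3|x|/2}$. Then $N\log f_0$, or
$E^{-1}\log(f/f_0)$, has the same limit. Eq.~\eqref{Y} gives
$\gamma^++\gamma^-=\gamma$. So $\gamma$ extends to an entire function with
$\gamma(\theta+\I\pi)=-\gamma(\theta)$. By the growth bound, it is a linear
combination of $\e^\theta$ and $\e^{-\theta}$.

(1) By evenness $\gamma=2\alpha\cosh\theta$. Eq.~\eqref{Kf} and the substitution
$y=N\e^{-|x|}$ give
\[
 0\le2\alpha\le\lim N\int\mathcal K\varepsilon
 =\frac{2\sqrt3}\pi\int_0^\infty\e^{-2\sqrt3y}dy=\frac1\pi .
\]
For $w=N\log B+\log f_0$, eq.~\eqref{pair} gives $Q(w)\to2\pi\alpha$. Hence
$h(f_0)\to-\alpha/2\pi\in[-1/4\pi^2,0]$. Proposition~\ref{prop:quant} forces
$h(f_0)=-1/60$ and $\alpha=\pi/30$.

(2) Here $\gamma=-A\e^\theta-A'\e^{-\theta}$. It is non-positive on $\R$, and its
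integral over $[0,1]$ is $-1$. So $A,A'\ge0$ and $c\le A+A'\le C$. Put
$g=\log(f/f_0)$ and keep $w=\log(B^Nf_0)$. The dilogarithm terms in $h(f)$ and
$h(f_0)$ differ by $O(E)$, and
\[
 Q(w+g)-Q(w)=N\langle\log B,g\rangle+O(E)=-2\pi NE\,(A+o(1)).
\]
Thus $2\pi\Delta=NE(A+o(1))$. In the same way $2\pi\Delta'=NE(A'+o(1))$.
\end{proof}

\begin{coro}\label{coro:gap}
Fix $C_0$. For large $N$, the states with $NE\le C_0$ have labels in a fixed
finite set, with $\Delta,\Delta'\ge0$ and $h-h'\in\Z$. Only $f_0$ has
$\Delta=\Delta'=0$. These states satisfy
\begin{equation}\label{asym}
 \log f=-\frac{2\pi}N\bigl(h\e^\theta+h'\e^{-\theta}\bigr)+o(N^{-1}),\qquad
 f(\I\pi/2)=\e^{-2\pi\I(h-h')/N},
\end{equation}
the first locally uniformly for $|\Im\theta|<\pi/2$. Furthermore, uniformly over
all states $f\ne f_0$,
\begin{equation}\label{gap}
 |f(0)|^N\le\exp\Bigl(\frac\pi{15}-\frac{4\pi}5+o(1)\Bigr).
\end{equation}
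\end{coro}

\begin{proof}
We have $\nu(\I\pi/2)=1$, so $f(\I\pi/2)$ is an eigenvalue of the shift, hence an
$N$-th root of unity. Since $\varepsilon(\I\pi/6)=0$, eq.~\eqref{Y} gives
$f(\I\pi/2)=f(\I\pi/6)/f(-\I\pi/6)$. By Proposition~\ref{prop:asym} this is
$\exp(-2\pi\I(h-h'+o(1))/N)$. As $h-h'\in\frac15\Z$, we get $h-h'\in\Z$ and the
second formula in eq.~\eqref{asym}. The remaining claims about labels, and the
first formula, follow directly from Proposition~\ref{prop:asym}.

In particular $\Delta+\Delta'\ge2/5$ for $f\ne f_0$. This gives eq.~\eqref{gap}
when $NE$ is bounded. When $NE$ is large, use eq.~\eqref{harnack}.
\end{proof}

\section{Proof of Theorems~\ref{thm:torus} and~\ref{thm:spec}}\label{sec:main}

We first bound the number of states, by reading the torus in both directions.

\begin{prop}\label{prop:sum}
For every $\delta>0$, the sums $\sum_{f\in\cF_N}\e^{-\delta NE(f)}$ are bounded
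in $N$.
\end{prop}

\begin{proof}
Put $Z(M,N)=\sum_{f\in\cF_N}f(0)^M$. It is symmetric by eq.~\eqref{cross}, and
its terms are non-negative when $M$ is even. For even $n\to\infty$,
Proposition~\ref{prop:asym}(1) and eq.~\eqref{gap} give
\begin{align*}
 Z(2n,n)&\le\e^{2\pi/15+o(1)}+\e^{-11\pi/15+o(1)}Z(n,n),\\
 Z(2n,2n)&\le\e^{\pi/30+o(1)}Z(n,2n).
\end{align*}
Hence $Z(2n,2n)\le C+\e^{-7\pi/10+o(1)}Z(n,n)$, and $Z(n,n)$ is bounded along
the powers of $2$.

Let $0<\delta'<1$, and choose a power of two $n$ with $\delta'N/2<n\le\delta'N$.
Then
\[
 \sum_{f\in\cF_N}|f(0)|^n=Z(N,n)\le\sum_{f\in\cF_n}|f(0)|^N
 \le\e^{CN/n}Z(n,n),
\]
which is bounded in $N$. Low states satisfy $|f(0)|\ge\e^{-CE}$ by
Lemma~\ref{lem:near}. Taking $\delta'$ small, we get the required bound for
their contribution.

For the other states, take an even $M$ within $2$ of $\sqrt N$. For
$0\le x\le1$, eq.~\eqref{cross} and Corollary~\ref{coro:dom} give
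\[
 \sum_{f\in\cF_N}f(x)^M=\sum_{f\in\cF_M}f(x)^N\le2^M\e^{CN/M}\le\e^{C\sqrt N}.
\]
Integrate over $x$. Jensen's inequality and $f_0\ge1$ yield
$\sum_{\cF_N}\e^{-ME}\le\e^{C\sqrt N}$. So the states with $E>N^{-1/3}$
contribute at most $\exp\bigl(C\sqrt N-(\delta N-M)N^{-1/3}\bigr)$, which tends
to $0$.
\end{proof}

Let $n_N(h,h')$ be the number of low states with label $(h,h')$. By
Propositions~\ref{prop:asym} and~\ref{prop:sum} it is bounded in $N$. Suppose
that, along a sequence of $N$, all these numbers converge to limits
$\tilde n(h,h')$. The same propositions show that
\[
 \mathcal Z(\tau)=\sum\tilde n(h,h')\,q^h\bar q^{\,h'}
\]
converges absolutely for $\Im\tau>0$. Let $|\alpha|<\pi/3$, $M/N\to r>0$ and
$K/N\to y$. Then
\begin{equation}\label{limit}
 \sum_{f\in\cF_N}f(\I\alpha)^Mf(\I\pi/2)^{-K}\longrightarrow
 \mathcal Z(y+\I r\e^{\I\alpha}).
\end{equation}
Indeed, the states with $NE\le C_0$ are given by eq.~\eqref{asym}. By
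eq.~\eqref{harnack} and Proposition~\ref{prop:sum}, the others contribute an
amount that tends to $0$ as $C_0\to\infty$, uniformly in $N$.

\begin{lemma}\label{lem:const}
For each label, $n_N(h,h')$ is constant for large $N$. The resulting series
satisfies $\mathcal Z(-1/\tau)=\mathcal Z(\tau)$.
\end{lemma}

\begin{proof}
Suppose that $n_N$ and $n_{N+1}$ differ at some label for infinitely many $N$.
Pass to a subsequence of these along which both converge at every label, giving
two different series $\mathcal Z_1$ and $\mathcal Z_2$. Fix $r$ and $\alpha$,
choose $M$ with $M/N\to r$, and pass to a further subsequence along which $n_M$
converges. By eqs.~\eqref{cross} and~\eqref{limit},
\[
 \mathcal Z_1(\I r\e^{\I\alpha})=\lim\sum_{f\in\cF_M}f(\I\alpha)^N
 =\lim\sum_{f\in\cF_M}f(\I\alpha)^{N+1}=\mathcal Z_2(\I r\e^{\I\alpha}).
\]
The two series agree on an open set. So their coefficients agree, a
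contradiction.

Thus eq.~\eqref{limit} holds along all $N$, with one series $\mathcal Z$. Now
eq.~\eqref{cross} gives
$\mathcal Z(\I r\e^{\I\alpha})=\mathcal Z(\I r^{-1}\e^{-\I\alpha})$. This is the
stated symmetry on an open set, and it extends by real analyticity.
\end{proof}

\begin{prop}\label{prop:unique}
We have $\mathcal Z=|\cG|^2+|\cH|^2$.
\end{prop}

\begin{proof}
By Corollary~\ref{coro:gap}, the labels that occur have both $h,h'$ in
$-\frac1{60}+\Z_{\ge0}$ or both in $\frac{11}{60}+\Z_{\ge0}$, and
$\tilde n(-\frac1{60},-\frac1{60})=1$. The holomorphic function
\[
 \mathcal Z(\tau,\tau')=\sum\tilde n(h,h')\,\e^{2\pi\I(h\tau+h'\tau')}
\]
restricts to $\mathcal Z(\tau)$ on $\tau'=-\bar\tau$. It is therefore invariant
under $(\tau,\tau')\mapsto(\tau+1,\tau'-1)$ and under
$(\tau,\tau')\mapsto(-1/\tau,-1/\tau')$.

Let $U$ be the span of the functions $\mathcal Z(\cdot,\tau')$. It is stable
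under the substitutions $\mathsf S:\tau\mapsto-1/\tau$ and
$\mathsf T:\tau\mapsto\tau+1$. So $U=U_0\oplus U_1$, with
$U_0\subset q^{-1/60}\mathbb C[[q]]$ and $U_1\subset q^{11/60}\mathbb C[[q]]$. On
these spaces $\mathsf T$ acts by $t_0=\e^{-\pi\I/30}$ and $t_1=\e^{11\pi\I/30}$.
We note that
\begin{equation}\label{none}
 \psi\in U_j\ \text{ and }\ \mathsf S\psi\in U_j\quad\Longrightarrow\quad\psi=0 .
\end{equation}
Indeed, $\mathsf S^2=(\mathsf S\mathsf T)^3=1$ would otherwise give $t_j^6=1$.

Take $\phi\in U_0$ and write $\mathsf S\phi=\phi'+\phi''$ with $\phi'\in U_0$ and
$\phi''\in U_1$. The relation
$\mathsf S\mathsf T\mathsf S=\mathsf T^{-1}\mathsf S\mathsf T^{-1}$ reads
\[
 t_1\phi+(t_0-t_1)\mathsf S\phi'=t_0^{-2}\phi'+(t_0t_1)^{-1}\phi'' .
\]
Since $t_0t_1(t_0-t_1)=2\sin(\pi/5)=1/a_0$, it follows that
$\mathsf S(\phi'-a_0\phi)\in U_0$. By eq.~\eqref{none}, $\phi'=a_0\phi$. As
$a_0^2+b_0^2=1$, the pair $(\phi,\phi_1)$ with $\phi_1=\phi''/b_0$ then
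transforms like $(\cG,\cH)$ in eq.~\eqref{modular}.

Consequently $(\phi\cH-\phi_1\cG)^6$ is a holomorphic modular function that
vanishes at the cusp, so it is zero. The function $\phi/\cG=\phi_1/\cH$ is thus
modular invariant. It is holomorphic, because the product $\cG$ has no zeros,
and it is bounded at the cusp. So it is constant.

We conclude that $U_0=\mathbb C\cG$ and $\cH\in U_1$. From any element of $U_1$
we can subtract a multiple of $\cH$ so that its image under $\mathsf S$ lies in
$U_1$. By eq.~\eqref{none}, $U_1=\mathbb C\cH$. The same argument applies in the
variable $\tau'$. Hence
$\mathcal Z(\tau,\tau')=c_0\cG(\tau)\cG(\tau')+c_1\cH(\tau)\cH(\tau')$. The
leading coefficient gives $c_0=1$, and eq.~\eqref{modular} forces $c_1=c_0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:torus} and~\ref{thm:spec}]
Comparing the residues of $B$ and $\rho$ at $u=\pi/5$ gives $1/(\nu W_0)=\kappa$
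at $\theta=\I\pi/6$. So the eigenvalues of $V_N(z_*)$ are the numbers
$\kappa^Nf(\I\pi/6)$. Since $\I\e^{\I\pi/6}=\omega$, Theorem~\ref{thm:spec}
follows from eqs.~\eqref{harnack} and~\eqref{asym}, Lemma~\ref{lem:const} and
Proposition~\ref{prop:unique}.

Send the site in column $j$ and row $j'$ to $j+j'\omega$. The square lattice
with its diagonals $ac$ becomes the triangular lattice. The matrix $T(0)$
imposes $\sigma_j=\sigma'_{j+1}$, and therefore
\[
 Z_L(z_*)=W_0^{-MN}\Tr\bigl(T(\pi/5)^MT(0)^{-K}\bigr)
 =\kappa^{MN}\sum_{f\in\cF_N}f(\I\pi/6)^Mf(\I\pi/2)^{-K}.
\]
Theorem~\ref{thm:torus} is now eq.~\eqref{limit} with $\alpha=\pi/6$.
\end{proof}

\section{Mayer Series and the Yang--Lee Edge}\label{sec:edge}

We return to general $t$. Two standard facts on the cluster expansion are
needed; see Ref.~\cite{SS}. First, the coefficients of the Mayer series
alternate in sign. Second, the expansion converges uniformly on all graphs of
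degree at most $6$ for $|z|<z_0$, with some $z_0>0$.

For $-z_0<z<0$, the second fact gives $\Tr V_N(z)^M=\Lambda_N(z)^M(1+o(1))$ as
$M\to\infty$, where $\Lambda_N(z)>0$ is continuous in $z$ and
$\Lambda_N(z)^{1/N}\to\kappa(z)$ as $N\to\infty$. In particular $\Lambda_N(z)$ is
a simple eigenvalue, and it is strictly dominant.

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
By eq.~\eqref{zt},
\[
 z=z_*\prod_{n\ge1}
 \Bigl(\frac{1-\varphi^{-1}p^{2n}+p^{4n}}{1+\varphi p^{2n}+p^{4n}}\Bigr)^5
 =z_*\bigl(1-5\sqrt5\,p^2+O(p^4)\bigr).
\]
Each factor has negative derivative for $0<p<1$, and the product tends to $0$ as
$p\to1$. So $t\mapsto z$ is an analytic diffeomorphism of $(0,\infty)$ onto
$(z_*,0)$.

The positive state gives the eigenvalue $\kappa_t^Nf_0(\I\pi/6)$ of $V_N(z)$,
where
\[
 \kappa_t=\frac1{\nu W_0}\Big|_{\theta=\I\pi/6}
 =\frac{6\sqrt3}5\,\frac{s'(0)\,s(\pi/5)^2}{s(2\pi/5)^3}
 \prod_{n\ge1}|B(n\ell+\I\pi/6)|^2 .
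\]
This eigenvalue is continuous in $t$. By the last step in the proof of
Proposition~\ref{prop:ground}, it equals $\Lambda_N(z)$ for small $t$. Since
$\Lambda_N$ is simple, the equality persists for $-z_0<z<0$. The bound
$1\le|f_0|\le\varphi$ then gives $\kappa(z)=\kappa_t$ on this interval.

Thus $\log\kappa_t$ continues the Mayer series analytically along $(z_*,0)$. By
Pringsheim's theorem the radius of convergence is at least $|z_*|$. As
$t\to\infty$ we have $\e^{-\ell}=p^{5/3}$ and
$\log|B(\ell+\I\pi/6)|^2=6\e^{-\ell}+O(\e^{-5\ell})$. Hence
\[
 \log\kappa_t=\log\kappa+6p^{5/3}+O(p^2).
\]
Substituting the expansion of $z$ gives the stated formula. It shows that $z_*$
is a singular point, so the radius of convergence is $\varphi^{-5}$.
\end{proof}

\end{document}
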